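\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\eps{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Fano manifolds of index beyond half the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a smooth variety $X^n\subset\PP^N$ with
$\omega_X=\cO_X(-\iota)$ and $\iota\geq(\frac12+\eps)n$ is a complete
intersection once $n$ is large in terms of $\eps$. The constant $\frac12$
is optimal. Two conjectures of Ionescu and Russo follow in all
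sufficiently large dimensions. The method also proves Hartshorne's
conjecture for manifolds of large dimension cut out by cubics.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the main result}
Throughout, $X^n\subset\PP V=\PP^{n+c}$ is a smooth irreducible complex
projective variety. We say that $X$ is {\it Fano of index $\iota$} if
$\omega_X\simeq\cO_X(-\iota)$ with $\iota>0$. For a general point $x\in X$,
we write $\cC_x\subset\PP T_xX$ for the variety of lines on $X$
through $x$.

The index is at most $n+1$. The classification for the four largest
values \cite{KO,Fuj,Mu,Me} has the following consequence.

\begin{theorem}[Kobayashi--Ochiai, Fujita, Mukai, Mella]
If $n\geq 11$ and $X^n\subset\PP V$ is Fano of index $\iota\geq n-2$,
then $X$ is a complete intersection.
\end{theorem}

How far can the bound on the index be lowered? The Grassmannian $G(2,m)$
in its Pl\"ucker embedding has dimension $n=2m-4$ and index $\frac n2+2$.
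For $m\geq5$ it is not a complete intersection, because its fourth Betti
number is two. So the bound cannot drop to $\frac n2+2$, however large
$n$ is. We prove that this is asymptotically the true threshold.

\begin{theorem}\label{main}
For every $\eps>0$ there is an $n_0(\eps)$ with the following property.
If $n\geq n_0(\eps)$ and $X^n\subset\PP V$ is Fano of index
$$\iota\geq\left(\tfrac12+\eps\right)n,$$
then $X$ is a complete intersection.
\end{theorem}

Nothing is assumed about the codimension, the degree or the equations
of $X$. The proof uses a compactness argument, and we do not obtain a
value for $n_0(\eps)$.

\subsection{Related work and problems}

\subsubsection{The conjectures of Ionescu and Russo}
Hartshorne \cite{Ha} conjectured that $X$ is a complete intersection
whenever $n>2c$. For Fano manifolds of codimension two this is a theorem
of Ballico and Chiantini \cite{BC}. Ionescu and Russo proposed that a
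Fano manifold with $\Pic X=\ZZ\cdot\cO_X(1)$ and index at least
$(2n+5)/3$ should be a complete intersection. They derived this from two
conjectural cases of Hartshorne's conjecture, namely for Fano manifolds
and for the varieties $\cC_x$, and proved it when $X$ is cut out by
quadrics \cite[Conjectures 3.2, 3.3, Proposition 3.6, Theorem 3.8]{IR}.
Theorem \ref{main} gives their index bound and their ``Hartshorne
conjecture for lines'' outside finitely many dimensions.

\begin{corollary}\label{ircor}
For all sufficiently large $n$ the following hold.
\begin{enumerate}
\item If $X^n$ is Fano of index at least $(2n+5)/3$, then $X$ is a
complete intersection.
\item Let $X^n$ be covered by lines and let $\cC$ be a component of
$\cC_x$ of dimension at least $(n-1)/2$. If $\dim\cC$ is more than twice
the codimension of $\cC$ in its linear span, then $\cC$ is a complete
intersection.
\end{enumerate}
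\end{corollary}

\subsubsection{Equations of low degree}
Suppose $X$ is cut out as a scheme by equations of degree at most $D$.
Bertram, Ein and Lazarsfeld \cite{BEL} showed that $X$ is a complete
intersection if $n\geq(2D-1)c$. For $D=2$, Ionescu and Russo \cite{IR}
reached Hartshorne's bound $n>2c$. In large dimension we reach it for
$D=3$.

\begin{theorem}\label{cubic}
Fix $D\geq3$ and let $n$ be sufficiently large. If $X^n\subset\PP^{n+c}$
is cut out as a scheme by equations of degree at most $D$, and
$n\geq(D-1)c$, then $X$ is a complete intersection.
\end{theorem}

\subsubsection{Varieties of small degree}
Fedorov \cite{Fe} has recently proved another conjecture stated in
\cite{IR}: a nondegenerate $X$ with $\deg X<n$ is a complete intersection
or $G(2,5)$. Such varieties are Fano of index at least $(n+3)/2$ when
$c\geq2$. He factors the Chern polynomial of the normal bundle, and then
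finds equations one at a time by Riemann--Roch and Kodaira vanishing. Our
proof has the same two stages and finds the equations in the same way.
In \cite{Fe} both the factorization and the transversality of the
equations come from extremal rays on the flag bundle of the normal bundle,
which is Fano because the degree is small. Here the degree may be
exponential in $n$, and both points need other arguments.

\subsubsection{What remains open}
We do not settle Corollary \ref{ircor} in the remaining dimensions, nor
Hartshorne's conjecture for Fano manifolds of low index. It is also
natural to ask whether $\eps n$ can be replaced by an absolute constant
in Theorem \ref{main}.

\subsection{Outline of the proof}
There are four steps.

(1) The Barth--Larsen theorem controls the Chern classes of the normal
bundle $\cN$ only up to degree $(n-c)/2$. By a theorem of Adams, it also
controls all the others modulo an integer that grows faster than any
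exponential in $n$. If $\deg X$ is at most exponential, the resulting
congruences between Chern numbers are equalities
(\S\S\ref{congsect}--\ref{multsect}).

(2) Positivity of Schur classes puts the Chern roots of $\cN$ near a real
interval, and the Schwarzenberger conditions then force them to be
integers (\S\S\ref{rootsect}--\ref{intsect}). Positivity and the
Schwarzenberger conditions were combined in codimension two by Holme and
Schneider \cite{HS}. Our estimate is modeled on P\'olya's argument for
integer-valued entire functions \cite{Po}.

(3) The equations supplied by Riemann--Roch are transverse along $X$.
Otherwise there would be a line having too high a contact with one of
them (\S\ref{contactsect}). This is a variant, for osculating lines, of
Ran's use of multisecant lines \cite{Ran}.

(4) A manifold with large secant defect has a secant variety that fills
the ambient space (\S\ref{secsect}). Applied to $\cC_x$ and to $X$, this
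shows that a Fano manifold of high index satisfies the hypotheses of
the first three steps (\S\ref{mainsect}).

\section{Chern numbers of the normal bundle}\label{chernsect}

Let $d=\deg X$, let $h$ be the hyperplane class, and let
$\hat T\subset V\otimes\cO_X$ be the bundle of affine tangent spaces. The
bundle
$$E=\cN(-1)=(V\otimes\cO_X)/\hat T$$
is globally generated. When $c\leq n$, define numbers $e_j$ and
$a_1,\dots,a_c\in\mathbb C$ by
$$e_j=\frac1d\int_Xc_j(E)h^{n-j},\qquad
e(z)=\sum_je_jz^j=\prod_{i=1}^c(1+a_iz),$$
and set
$$r=e_1,\qquad p_2=\sum_ia_i^2=e_1^2-2e_2.$$
If $\Pic X=\ZZ h$, then $\omega_X=\cO_X(r-n-1)$. Global generation and the
self-intersection formula $c_c(\cN)=dh^c$ give
\begin{equation}\label{sumej}
e_j\geq0,\qquad \sum_je_j=d.
\end{equation}

We say that $\cN$ {\it has type $(d_1,\dots,d_c)$} on a subvariety
$W\subset X$ if every polynomial in $h$ and the Chern classes of $\cN$ has
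the same integral over $W$ as the corresponding polynomial for
$\bigoplus\cO_X(d_i)$.

\begin{theorem}\label{num}
Fix $A\geq2$ and $\eps>0$, and let $n$ be sufficiently large. Suppose that
for some real number $b$,
$$0\leq b\leq\frac{n-c}2-\eps n,\qquad p_2\leq b^2,\qquad
r\leq An,\qquad d\leq A^n.$$
Then the numbers $d_i=a_i+1$ are positive integers with product $d$, and
$\cN$ has type $(d_1,\dots,d_c)$ on every subvariety of degree at most
$A^n$.
\end{theorem}

For the proof, fix a sequence of varieties satisfying the hypotheses,
with $n\to\infty$. It is enough to prove the conclusion for the large
terms of some subsequence. Asymptotic notation refers to this sequence,
and all statements in this section are for $n$ large. Put
$$w=\left\lfloor\frac{n-c}2\right\rfloor\geq\eps n-1,\qquad
\tr\phi=\sum_{i=1}^c\phi(a_i)\quad\text{for }\phi\in\mathbb C[u].$$

\subsection{A congruence}\label{congsect}
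We use two results from topology. The Barth--Larsen theorem \cite{Lar} says
that $\pi_k(\PP V,X)=0$ for $k\leq n-c+1$. In particular
$H^k(\PP V,\ZZ)\simeq H^k(X,\ZZ)$ for $k\leq2w$, and
\begin{equation}\label{barth}
c_j(E)=e_jh^j\qquad(j\leq w).
\end{equation}
Adams' theorem \cite[Theorem 1]{Ad} says that if $Y$ is a
$(2w-1)$-connected finite complex and $\xi\in\tilde K(Y)$, then
$\Delta(k)\ch_{w+k}(\xi)$ comes from an integral class, where
$$\Delta(k)=\prod_{\ell\text{ prime}}\ell^{\lfloor k/(\ell-1)\rfloor}.$$

\begin{lemma}\label{cong}
There are integers $\nu_j$, $j\in\ZZ$, almost all zero, such that
\begin{equation}\label{quad}
\tr\phi=\sum_j\nu_j\phi(j)\qquad\text{whenever }\deg\phi\leq w.
\end{equation}
Moreover there is an integer $M\geq n^{\eps n/5}$ such that, for every such
choice of the $\nu_j$,
$$c(E)\equiv\prod_j(1+jh)^{\nu_j}\pmod M$$
in the ring $R=H^*(X,\ZZ)/\mathrm{torsion}$.
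\end{lemma}

\begin{proof}
By Barth--Larsen, a linear embedding $\PP^w\to\PP V$ is homotopic to a
continuous map $f:\PP^w\to X$. The topological $K$-group of $\PP^w$ is
generated by the bundles $\cO(j)$, and the Chern character is injective on
it. By \eqref{barth}, $\ch(f^*E)=\sum_i\exp(a_ih)$. Hence \eqref{quad} is
equivalent to $f^*E=\sum\nu_j\cO(j)$ in $K(\PP^w)$, and the $\nu_j$ exist.

Given such $\nu_j$, let $\xi=E-\sum\nu_j\cO_X(j)\in K(X)$. Since
$f^*\xi=0$, the class $\xi$ is pulled back from the mapping cone of $f$,
which is $2w$-connected. So $\ch_l(\xi)=0$ for $l\leq w$, and
$\Delta(l-w)\ch_l(\xi)\in R$ for $l>w$. We have
$$\log c(\xi)=\sum_{l=w+1}^n(-1)^{l-1}(l-1)!\,\ch_l(\xi).$$
Let $\ell$ be a prime with $\sqrt n+1<\ell\leq n^{3/4}$. For $w<l\leq n$,
the $\ell$-adic valuation of $(l-1)!/\Delta(l-w)$ is at least
$$\frac l\ell-1-\frac{l-w}{\ell-1}
=\frac w{\ell-1}-\frac l{\ell(\ell-1)}-1\geq\frac w\ell-2.$$
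Thus $\log c(\xi)$ is divisible by $\ell^{\lfloor w/\ell\rfloor-2}$ in
$R\otimes\ZZ_{(\ell)}$. Its powers of exponent greater than $n/w$ vanish,
and $n/w<\ell$. Exponentiating, we see that $c(\xi)-1\in R$ is divisible
by the same power of $\ell$. Let $M$ be the product of these prime powers.
Mertens' estimate $\sum_{\ell\leq x}(\log\ell)/\ell=\log x+O(1)$ gives
$\log M=(\frac14+o(1))\,w\log n$.
\end{proof}

\subsection{Beyond the Barth--Larsen range}\label{multsect}
Write $\prod(1+jz)^{\nu_j}=\sum\gamma_jz^j\in\ZZ[[z]]$. By Lemma
\ref{cong}, the integers $de_j$ satisfy
\begin{equation}\label{dej}
de_j\equiv d\gamma_j\pmod M\qquad(0\leq j\leq n).
\end{equation}

\begin{lemma}\label{mult}
Let $W\subset X$ be a subvariety of degree at most $A^n$. If
$j_1+\dots+j_k+l=\dim W$, then
$$\int_Wc_{j_1}(E)\cdots c_{j_k}(E)\,h^l=e_{j_1}\cdots e_{j_k}\deg W.$$
\end{lemma}

\begin{proof}
First let $W'$ be any effective cycle of pure dimension at least $j$ with
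$d^3\deg W'<M$. Let $\Omega\subset X$ be the preimage, under the Gauss
map, of a general special Schubert variety representing $c_j$. By
Kleiman's transversality theorem, $\Omega$ represents $c_j(E)$, so it has
degree $de_j\leq d^2$. By the same theorem, $c_j(E)\cap[W']$ is
represented by the reduced intersections of $\Omega$ with the components
of $W'$, counted with the multiplicities of those components. The refined
B\'ezout theorem in $\PP V$ \cite[Example 8.4.2]{Ful} gives
$$0\leq\deg(c_j(E)\cap[W'])\leq d^2\deg W'.$$
Now $d\deg(c_j(E)\cap[W'])$ and $de_j\deg W'$ are integers in $[0,M)$, and
both are congruent to $d\gamma_j\deg W'$. They are therefore equal. So
$c_j(E)\cap[W']$ is represented by an effective cycle of degree
$e_j\deg W'\leq d\deg W'$.

In the given monomial, the factors with $j_i\leq w$ are handled by
\eqref{barth}. There are at most $n/w\leq2/\eps$ others. We may apply the
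previous paragraph to them in turn, because
$d^{3+2/\eps}A^n=\exp O(n)<M$.
\end{proof}

In view of \eqref{sumej} and Lemma \ref{mult}, it remains to show that the
$a_i$ are nonnegative integers.

\subsection{Location of the Chern roots}\label{rootsect}
For a partition $\lambda$, let $s_\lambda$ be the Schur polynomial
evaluated at $a_1,\dots,a_c$, so that $s_{(1^j)}=e_j$. Schur classes of a
globally generated bundle are nonnegative \cite[Example 12.1.7]{Ful}.
Lemma \ref{mult} with $W=X$ therefore gives
\begin{equation}\label{schur}
s_\lambda\geq0\qquad(|\lambda|\leq n).
\end{equation}
By Pieri's rule, $e_{j+k}\leq e_je_k$. In particular $e_j\leq r^j$, so that
$e(z)\neq0$ when $2r|z|<1$. Thus
\begin{equation}\label{crude}
|a_i|\leq2An.
\end{equation}

We need the theorem of Aissen, Schoenberg, Whitney and Edrei
\cite{ASW,Ed}: if $G(z)=\sum g_jz^j$ has $g_0=1$ and all minors of the
matrix $(g_{j-i})$ are nonnegative, then
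\begin{equation}\label{edrei}
G(z)=\exp(\theta z)\prod_i\frac{1+\alpha_iz}{1-\beta_iz}
\end{equation}
with $\theta,\alpha_i,\beta_i\geq0$ and $\sum(\alpha_i+\beta_i)<\infty$.
We also need a formula of Okounkov and Olshanski
\cite[Theorem 8.1 and \S11]{OO}. Let $f^{\lambda}$ and $f^{\lambda/\mu}$
denote the numbers of standard tableaux of the indicated shapes. For
$|\lambda|=n$,
\begin{equation}\label{oo}
\frac{f^{\lambda/(1^j)}}{f^\lambda}=\frac{(n-j)!}{n!}
\sum_{i_1<\dots<i_j}(\lambda_{i_1}+j-1)(\lambda_{i_2}+j-2)\cdots
\lambda_{i_j}.
\end{equation}
The averaging over partitions in the next proof is in the manner of
Vershik and Kerov \cite{VK}.

\begin{lemma}\label{roots}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item The largest distance from an $a_i$ to the interval $[0,b]$ is $o(n)$.
\item For each fixed $\kappa>0$, the number of $i$ with $|a_i|>\kappa n$ is
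bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $0\leq e_j/n^j\leq A^j$, we may assume that $e_j/n^j$ has a limit
$g_j$ for each $j$, and that $b/n$ converges. We claim that
\begin{equation}\label{entire}
g_j\leq g_1^j/j!.
\end{equation}
This is clear if $g_1=0$, so assume $g_1>0$. Then $r\to\infty$. For every
$j\leq n$, Pieri's rule gives
\begin{equation}\label{pieri}
e_jr^{n-j}=\sum_{|\lambda|=n}f^{\lambda/(1^j)}s_\lambda.
\end{equation}
Fix $0<\eta<1$ and let $k=\lceil\eta n\rceil$. Call $\lambda$ {\it long} if
it has at least $k$ rows. In that case, consider the irreducible
representation of $\mathfrak S_n$ indexed by $\lambda$. The subspace on
which $\mathfrak S_k$ acts by the sign is nonzero, has dimension
$f^{\lambda/(1^k)}$, and is stable under
$\mathfrak S_k\times\mathfrak S_{n-k}$. Its translates span the
representation, so $f^\lambda\leq\binom nkf^{\lambda/(1^k)}$. Hence, by
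\eqref{schur} and \eqref{pieri},
$$r^{-n}\sum_{\lambda\text{ long}}f^\lambda s_\lambda
\leq\binom nk e_kr^{-k}\leq(2A)^nr^{-k}\longrightarrow0.$$
If $\lambda$ is not long, the sum in \eqref{oo} is at most $(n+kj)^j/j!$.
Now fix $j$ and divide \eqref{pieri} by $r^n=\sum f^\lambda s_\lambda$.
Using $f^{\lambda/(1^j)}\leq f^\lambda$ for the long partitions, we get
$g_j/g_1^j\leq(1+\eta j)^j/j!$. Letting $\eta\to0$ proves \eqref{entire}.

So $G(z)=\sum g_jz^j$ is entire. The minors of $(e_{j-i})$ are skew Schur
polynomials, which are nonnegative combinations of the $s_\lambda$. By
\eqref{schur}, all minors of $(g_{j-i})$ are nonnegative. Thus $G$ has the
form \eqref{edrei}, with every $\beta_i=0$.

Next, $e(z/n)\to G(z)$ uniformly on compact sets. Indeed, given $B\geq1$,
by \eqref{entire} there is a $J$ such that $e_J/n^J\leq(2B)^{-J}$ for large
$n$. Then $e_j/n^j\leq A^J(2B)^{-J\lfloor j/J\rfloor}$ for all $j$, which
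gives dominated convergence on $|z|\leq B$.

The zeros of $e(z/n)$ are the numbers $-n/a_i$ with $a_i\neq0$. Hurwitz's
theorem gives (2). It also shows that every nonzero limit point of the
numbers $a_i/n$, which are bounded by \eqref{crude}, is one of the
$\alpha_i$. Finally,
$$\sum\alpha_i^2=g_1^2-2g_2=\lim p_2/n^2\leq(\lim b/n)^2,$$
which gives (1).
\end{proof}

\subsection{Integrality of the Chern roots}\label{intsect}
Put
$$m=\lfloor\eps n/4\rfloor,\qquad m'=\lfloor b\rfloor+m,\qquad
I=\{-m,-m+1,\dots,m'\}.$$
The hypothesis on $b$ gives $|I|\leq w-\eps n/3$.

\subsubsection{The $\nu_j$ may be supported on $I$}
For $|I|\leq l\leq w$, let $\phi_l(u)=\binom{u+m}l$. By \eqref{quad},
$\tr\phi_l$ is an integer. By Lemma \ref{roots}(1) there is a positive
integer $t=o(n)$ such that each root $a=a_i$ is within $t$ of some integer
$k\in[0,b]$. Let $k'=k+m$ and $k''=l-1-k'$. Both are at least $m$. From
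$|a-j|\leq|k-j|+t$ we obtain
$$|\phi_l(a)|\leq\frac t{l!}\cdot\frac{(k'+t)!}{t!}\cdot\frac{(k''+t)!}{t!}
\leq t\binom{n+t}t^2\binom{k'+k''}{k'}^{-1}\leq2^{-m}\exp o(n).$$
Hence $|\tr\phi_l|<1$, and so $\tr\phi_l=0$.

The $\phi_l$ span the polynomials of degree at most $w$ that vanish on $I$.
The Lagrange interpolation polynomials of $I$ are
$$\Lambda_j(u)=\binom{u+m}{j+m}\binom{m'-u}{m'-j}\qquad(j\in I),$$
and they are integer-valued. It follows that \eqref{quad} holds with the
integers $\nu_j=\tr\Lambda_j$ for $j\in I$, and $\nu_j=0$ otherwise. We use
this choice from now on. Since $|\binom ul|\leq2^{|u|+l+1}$, by
\eqref{crude} there is a constant $C=C(A)$ with
\begin{equation}\label{lagr}
|\Lambda_j(a_i)|\leq C^n,\qquad|\nu_j|\leq nC^n.
\end{equation}

\subsubsection{Few of the $\nu_j$ are nonzero}
Let $\kappa=\eps/30$, and choose $0<\kappa'<\kappa$ with
$C(\kappa'/\kappa)^{\eps/5}<\frac12$. Let $a_1,\dots,a_q$ be the roots of
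modulus greater than $\kappa'n$. By Lemma \ref{roots}(2), $q$ is bounded.
Suppose $j\in I$ has $|j|>\kappa n$ and $|j-a_i|\geq1$ for $i\leq q$. The
polynomial
$$\phi(u)=\Lambda_j(u)\left(\frac uj\right)^m\prod_{i=1}^q\frac{u-a_i}{j-a_i}$$
has degree at most $w$. It equals $1$ at $j$ and vanishes on the rest of
$I$. Therefore
$$|\nu_j|=|\tr\phi|\leq\sum_{i>q}|\phi(a_i)|
\leq nC^n(\kappa'/\kappa)^m(4An)^q<1.$$
So the set $S=\{j\mid\nu_j\neq0\}$ has at most
$2\kappa n+1+2q\leq\eps n/10$ elements.

\subsubsection{End of the proof of Theorem \ref{num}}
Define polynomials with integer coefficients by
$$\Pi=\prod_{j\in S}(1+jz),\qquad
\Theta=\Pi\sum_{j\in S}\frac{j\nu_j}{1+jz},\qquad
\Psi=d\,(\Pi e'-\Theta e).$$
The series $\gamma=\prod(1+jz)^{\nu_j}$ satisfies $\Pi\gamma'=\Theta\gamma$.
Since $\deg\Psi\leq c+|S|<n$, the congruences \eqref{dej} show that every
coefficient of $\Psi$ is divisible by $M$. On the other hand, by
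\eqref{sumej} and \eqref{lagr}, each has absolute value at most
$$d^2(n+1)^{|S|}\Big(n+\sum|\nu_j|\Big)\leq n^{\eps n/10}\exp O(n)<M.$$
Hence $\Psi=0$, that is, $e'/e=\sum j\nu_j/(1+jz)$. Comparing poles, every
nonzero $a_i$ is an integer. None is negative, because $e(z)>0$ for
$z>0$. \qed

\section{Lines with high contact}\label{contactsect}

In this section $X$ is nondegenerate, $1\leq c\leq n$, and
$\omega_X=\cO_X(r-n-1)$ with $r\leq n$. We assume that there are positive
integers $d_1\leq\dots\leq d_c$ with product $d$ such that $\cN$ has type
$(d_1,\dots,d_c)$ on every subvariety of degree at most $2^{c+r}d$. In
particular $r=\sum(d_i-1)$.

Call forms $P_1,\dots,P_j\in I(X)$ {\it transverse} if their differentials
are linearly independent at every point of $X$.

\begin{lemma}\label{prime}
Transverse forms $P_1,\dots,P_j$ are a regular sequence and generate a
prime ideal. If $j=c$, this ideal is $I(X)$.
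\end{lemma}

\begin{proof}
Every component of their zero scheme has codimension at most $j\leq n$, so
it meets $X$. The scheme is smooth of codimension $j$ along the connected
set $X$. It is therefore irreducible of codimension $j$ and generically
reduced. Being a complete intersection, it is reduced.
\end{proof}

\begin{lemma}[cf.\ {\cite[\S4]{Fe}}]\label{rr}
We have $d_1\geq2$. If $j<c$ and $P_1,\dots,P_j$ are transverse of degrees
$d_1,\dots,d_j$, then $I(X)$ contains a form of degree $d_{j+1}$ that is
not in $(P_1,\dots,P_j)$.
\end{lemma}

\begin{proof}
Let $X_0\subset\PP V$ be a smooth complete intersection of degrees
$d_1,\dots,d_c$. By Riemann--Roch, $X$ and $X_0$ have the same Hilbert
polynomial. Both are Fano, so Kodaira vanishing gives
$h^0(\cO_X(k))=h^0(\cO_{X_0}(k))$ for $k\geq0$. As $X$ is nondegenerate, the
case $k=1$ shows that $d_1\geq2$. For $k=d_{j+1}$, this common dimension is
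smaller than that of the degree $k$ part of the polynomial ring modulo a
regular sequence of degrees $d_1,\dots,d_j$. This gives the required form.
\end{proof}

\begin{proposition}\label{contact}
Let $0\leq j<c$, let $P_1,\dots,P_j$ be transverse of degrees
$d_1,\dots,d_j$, and suppose that
\begin{equation}\label{room}
\sum_{i\leq j}(d_i-1)+(c-j)d_{j+1}\leq n.
\end{equation}
Then there is a form $P$ of degree $d_{j+1}$ such that $P_1,\dots,P_j,P$ are
transverse.
\end{proposition}

\begin{proof}
Put $q=d_{j+1}$ and take $P$ as in Lemma \ref{rr}. By Lemma \ref{prime}
there is a vector $y\in V$ with
$$P_1(y)=\dots=P_j(y)=0,\qquad P(y)\neq0.$$
Let $\cN'$ be the kernel of
$(dP_1,\dots,dP_j):\cN\to\bigoplus_{i\leq j}\cO_X(d_i)$, a bundle of rank
$c-j$. We must show that the section $dP$ of $\cN'^*(q)$ has no zeros.
Suppose that $W$ is an irreducible component of its zero set. Then $W$ has
codimension $s\leq c-j$ in $X$.

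\smallskip
{\it The degree of $W$.} Let $B\to X$ be the bundle of lines in
$\bigoplus_{i\leq j+1}\cO_X(1-d_i)$, and let $\zeta=c_1(\cO_B(1))$, a nef
class. The differentials of $P_1,\dots,P_j,P$ give a map
$\cO_B(-1)\to V^*\otimes\cO_B$, and hence a linear system in $|\zeta|$. Its
base locus maps bijectively onto the zero set of $dP$. Let $\tilde W$ be
the component over $W$. It has codimension $j+s$ in $B$.

Choose irreducible varieties
$B=B_0\supset B_1\supset\dots\supset B_{j+s}=\tilde W$, where $B_{k+1}$ is a
component of the intersection of $B_k$ with a member of the system not
containing $B_k$. Since $\zeta$ and $h$ are nef, the numbers
$\zeta^{j+s-k}h^{n-s}\cdot B_k$ do not increase with $k$. For $k=0$ we get
$d$ times the complete symmetric polynomial of degree $s$ in
$d_1-1,\dots,d_{j+1}-1$. As $(q-1)s\leq(q-1)(c-j)\leq r$, we find
$$\deg W\leq d\binom{j+s}s(q-1)^s\leq2^{c+r}d.$$
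So $\cN$ has type $(d_1,\dots,d_c)$ on $W$.

\smallskip
{\it A line through $[y]$.} For $k\geq1$, let $W_k$ be the closed set of
$[x]\in W$ such that, as polynomials in $\tau$,
$$P_i(x+\tau y)=0\quad(i\leq j),\qquad
F(x+\tau y)\equiv0\bmod\tau^k\quad(F\in I(X)).$$
The set $W_1$ is cut out in $W$ by the coefficients of
$\tau,\dots,\tau^{d_i-1}$ in $P_i(x+\tau y)$, for $i\leq j$. These are forms
in $x$ of degrees $d_i-1,\dots,1$.

Let $[x]\in W_k$. Write $\mathfrak m_x$ for the maximal ideal of
$\cO_{V,x}$, and $I_x$ for the ideal of the cone over $X$. The functional
sending $F\in I_x$ to the coefficient of $\tau^k$ in $F(x+\tau y)$ vanishes
on $\mathfrak m_xI_x$. It is thus a normal vector
$\Phi_k(x)\in V/\hat T_x$. (For $k\geq 2$ it is, up to a constant, the
$k$-th Fubini form of \cite[\S3.5]{IL} evaluated on $y$.) Pairing with
differentials of homogeneous equations shows that $\Phi_k$ is regular and
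homogeneous of degree $1-k$ in $x$. It is annihilated by
$dP_1,\dots,dP_j$. So $\Phi_k$ is a section of $\cN'(-k)$ over $W_k$, and its
zero set is $W_{k+1}$.

It follows that the class
$$\prod_{k=1}^{q-1}c_{c-j}(\cN'(-k))\cdot
\prod_{i\leq j}(d_i-1)!\,h^{d_i-1}\cap[W]$$
is represented by a cycle supported on $W_q$. Its dimension is nonnegative
by \eqref{room}. Its degree is
$$\deg W\cdot\prod_{i\leq j}(d_i-1)!\cdot
\prod_{k=1}^{q-1}\prod_{i>j}(d_i-k)\neq0.$$
Hence there is a point $[x]\in W_q$.

\smallskip
{\it The contradiction.} Since $[x]\in W$, there are constants $\lambda_i$
with $P-\sum\lambda_iP_i\in\mathfrak m_xI_x$. Restricting to the line gives
$P(x+\tau y)\equiv0\bmod\tau^{q+1}$. But the coefficient of $\tau^q$ in this
polynomial is $P(y)\neq0$.
\end{proof}

\section{Degenerate secant varieties}\label{secsect}

Let $Z^p\subset\PP V$ be smooth, irreducible and nondegenerate. Let
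$\sigma(Z)$ be its secant variety and $\delta=2p+1-\dim\sigma(Z)$ its
secant defect. If $\sigma(Z)\neq\PP V$, then $\delta\leq p/2$ by Zak's
theorem \cite{Zak}. We need $\delta=o(p)$.

When the entry loci are quadrics, more is known from Russo's divisibility
theorem \cite{Ru}; see also the Clifford modules of \cite{Lan}. Nash
\cite{Na} derived that theorem from a relation in the $K$-theory of the
tangent locus. The sequence \eqref{ulrich} below is a version of his
relation that needs no hypothesis on the entry locus.

\begin{proposition}\label{secant}
If $\sigma(Z)\neq\PP V$ and $\delta\geq3$, then
$(\delta-3)!\leq(16\pi)^p$.
\end{proposition}

\begin{proof}
Let $Z^{[2]}$ be the Hilbert scheme of length two subschemes of $Z$. Its
universal family is the blow-up $\tilde Z$ of $Z\times Z$ along the
diagonal. The double cover $\psi:\tilde Z\to Z^{[2]}$ is ramified along the
exceptional divisor $\PP TZ$. Let $\cP$ be the pullback of $\hat T^*$ to
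$\tilde Z$ under the first projection.

Fix a general point $[u]\in\sigma(Z)$, with affine tangent space
$\TT\subset V$. Note that $[u]\notin Z$. Let
$$\bar\Sigma\subset Z^{[2]},\qquad\Sigma=\psi^{-1}(\bar\Sigma),\qquad
\Gamma=\Sigma\cap\PP TZ$$
be the schemes where the corresponding line passes through $[u]$. These
are the fibers over $[u]$ of the tautological $\PP^1$-bundles on
$Z^{[2]}$, $\tilde Z$ and $\PP TZ$. All three bundles map onto $\sigma(Z)$.
For the last, this is the theorem of Fulton and Hansen \cite{FH} that the
tangential and secant varieties coincide when $\delta>0$. By generic
smoothness, the three maps are submersions along these fibers. So
$\bar\Sigma$ and $\Sigma$ are smooth of dimension $\delta$, and $\Gamma$ is
a nonempty smooth divisor in $\Sigma$.

\smallskip
{\it A trivial subbundle of $\psi_*\cP$.} Restriction of linear forms gives
a map $V^*\otimes\cO\to\psi_*\cP$. We check that its kernel is $\TT^\perp$
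at every point of $\bar\Sigma$. At a reduced point $\{[x],[y]\}$, the kernel
is the annihilator of $\hat T_x+\hat T_y$. At a nonreduced point, choose a
local parametrization $\varphi$ of the cone over $Z$, and write
$u=\partial_v\varphi$ at that point. The kernel is then the annihilator of
the span of the vectors $\partial_i\varphi$ and
$\partial_v\partial_i\varphi$. In each case the span is the image of the
differential of one of the submersions above, so it equals $\TT$. Thus
$\TT^*\otimes\cO_{\bar\Sigma}$ is a subbundle of
$\psi_*\cP|_{\bar\Sigma}$.

Since $\sigma(Z)$ is nondegenerate and is not $\PP V$, it is not linear.
So there is a $\lambda\in\TT^\perp$ whose restriction to the cone over
$\sigma(Z)$ has nonzero Hessian $Q$ at $u$. Let $U=\TT/\ker Q\neq0$. At a
reduced point of $\bar\Sigma$, write $u=x+y$. Under the addition map,
$\lambda$ pulls back to $\lambda(x)+\lambda(y)$, whose Hessian has no mixed
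terms. Hence $Q(\hat T_x,\hat T_y)=0$. The images $U_x,U_y$ of
$\hat T_x,\hat T_y$ in $U$ are orthogonal and span $U$. As $Q$ is
nondegenerate on $U$, we get $U=U_x\oplus U_y$. Dually,
$$U^*=U_x^*\oplus U_y^*\subset\hat T_x^*\oplus\hat T_y^*.$$
This says that the subbundle $U^*\otimes\cO_{\bar\Sigma}$ of
$\psi_*\cP|_{\bar\Sigma}$ is stable under multiplication by
$\psi_*\cO_\Sigma$ on a dense open set. Being a subbundle, it is stable
everywhere. Therefore
$$U^*\otimes\cO_{\bar\Sigma}=\psi_*\tilde\cA$$
for a coherent sheaf $\tilde\cA$ on $\Sigma$. This sheaf is maximal
Cohen--Macaulay, and so locally free.

\smallskip
{\it Restriction to $\Gamma$.} Replace $\Gamma$ by one of its components.
Near it, $\tilde\cA$ has rank $k=\frac12\dim U$, and $1\leq k\leq p$. The
map $\Gamma\to Z$ is injective, so $\cO_\Gamma(1)$ is ample. The normal
bundle of $\Gamma$ in $\Sigma$ is the tautological line bundle of $\PP TZ$.
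Its fiber at $[x]$ is
$\operatorname{Hom}(\langle x\rangle,\langle x,u\rangle/\langle x\rangle)$,
so it is $\cO_\Gamma(1)$. Let $\cA=\tilde\cA|_\Gamma$. Restricting
$\tilde\cA$ to the divisor $2\Gamma=\psi^{-1}(\psi(\Gamma))$ and pushing
forward, we obtain an exact sequence
\begin{equation}\label{ulrich}
0\to\cA(-1)\to\cO_\Gamma^{\oplus2k}\to\cA\to0.
\end{equation}

\smallskip
{\it The estimate.} By \eqref{ulrich},
$\ch(\cA)=k(1+\tanh(h/2))$. Let $l$ be the odd number among $\delta-2$ and
$\delta-1$. Then $l\leq\dim\Gamma$, and we write $l!\ch_l(\cA)=\theta h^l$.
The expansion
$$\tanh\frac z2=\sum_{j>0\text{ odd}}\frac{4z}{z^2+j^2\pi^2}$$
gives $|\theta|\geq l!/\pi^{l+1}$.

For an upper bound, write $c_j(\cA)=\alpha_jh^j$ and
$c_j(\cA^*(1))=\beta_jh^j$ for $j\leq l$. Both bundles are globally generated
by \eqref{ulrich} and its dual, and
$$c(\cA)\,c(\cA(1))=(1+h)^{2k}=c(\cA^*(1))\,c(\cA^*(2)).$$
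All four factors have nonnegative coefficients, so
$0\leq\alpha_j,\beta_j\leq\binom{2k}j$. Also
$c(\cA)^{-1}=c(\cA(-1))=\sum(-1)^j\beta_jh^j$. Newton's formula now gives
$$|\theta|\leq\sum_jj\alpha_j\beta_{l-j}\leq l\cdot16^k.$$
Hence $(l-1)!\leq\pi^{l+1}16^k$. Since $\delta-3\leq l-1$ and
$l+1\leq\delta\leq p$, the proposition follows.
\end{proof}

\section{Proof of the main theorem}\label{mainsect}

We begin with an estimate for $p_2$. Suppose $\Pic X=\ZZ h$, and let the
Harder--Narasimhan quotients of $E$ have ranks $r_k$ and first Chern classes
$r_k\mu_kh$. Then $\sum r_k\mu_k=r$, and $\mu_k\geq0$ because $E$ is
globally generated. Bogomolov's inequality \cite[Theorem 7.3.1]{HL} says
that a slope semistable torsion free sheaf $F$ satisfies
$2\ch_2(F)h^{n-2}\leq c_1(F)^2h^{n-2}/\operatorname{rk}F$. Summing over the
quotients,
\begin{equation}\label{bog}
p_2\leq\sum_kr_k\mu_k^2.
\end{equation}

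\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $X$ is nondegenerate, that $c\geq1$, and that
$\iota\geq(n+3)/2$. Then $X$ has Picard number one \cite{Wi}. Since
$2\iota>n+1$, the class $h$ generates $\Pic X$, and $X$ is covered by lines
by Mori's theorem. Moreover $\cC_x\subset\PP^{n-1}$ is smooth, irreducible
and nondegenerate of dimension $\iota-2$; see \cite{Hw} or
\cite[Theorem 2.2]{IR}. Let $\cK$ be the irreducible covering family of
lines. We have $c_1(E)=rh$ with
$$r=n+1-\iota\leq\left(\tfrac12-\eps\right)n+1.$$
Take $n$ so large that, by Proposition \ref{secant}, the following holds:
\begin{itemize}
\item[$(*)$] a smooth nondegenerate variety of dimension at most $n$ and
secant defect at least $2\iota-n-1$ has secant variety equal to the
ambient space.
\end{itemize}
This is possible because $2\iota-n-1\geq2\eps n-1$.

\smallskip
{\it The degree.} If $\sigma(\cC_x)\neq\PP^{n-1}$, then $\cC_x$ has secant
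defect at least $2(\iota-2)+1-(n-2)=2\iota-n-1$, contrary to $(*)$. So
$\sigma(\cC_x)=\PP^{n-1}$. Hwang and Kebekus show that two general points
of $X$ are then joined by a chain of two lines of $\cK$
\cite[Theorem 3.12]{HK}. They also show that, consequently, a nonzero
section of $\cO_X(k)$ vanishes to order at most $2k$ at a general point
\cite[Proposition 2.6]{HK}. Thus $h^0(\cO_X(k))\leq\binom{n+2k}n$ for all
$k$, and
$$d\leq2^n.$$

\smallskip
{\it The codimension.} For a general line $L$ of $\cK$, write
$E|_L=\bigoplus\cO(b_i)$. The $b_i$ are nonnegative and have sum $r$. Let
$\rho\leq r$ be the number of them that are positive. By semicontinuity,
$h^0(L,E^*)\geq c-\rho$ for every line $L$ of $\cK$. The space $H^0(L,E^*)$
consists of the linear forms that vanish on $\hat T_z$ for all $z\in L$.

Join general points $x,y\in X$ by lines $L_1,L_2$ of $\cK$ meeting at $z$.
The two spaces $H^0(L_i,E^*)$ lie in the $c$-dimensional space $E_z^*$. So
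at least $c-2\rho$ independent linear forms vanish on $\hat T_x+\hat T_y$.
By Terracini's lemma, $\dim\sigma(X)\leq n+2\rho$. The secant defect of $X$
is therefore at least $n+1-2r=2\iota-n-1$. Now $(*)$ gives
$\sigma(X)=\PP V$, and so
$$c\leq2\rho\leq2r\leq n.$$

\smallskip
{\it The second Chern class.} Let $E'\subset E$ be the step of the
Harder--Narasimhan filtration made up of the slopes $\mu_k>1$. It is a
subbundle outside a set of codimension two, which a general line of $\cK$
avoids \cite[II.3.7]{Ko}. Restricting $E'(-1)$ to such a line, we get
$$\sum_{\mu_k>1}r_k(\mu_k-1)\leq\sum_{b_i>0}(b_i-1)=r-\rho.$$
In particular every $\mu_k\leq r-\rho+1$. By \eqref{bog},
$$p_2\leq r+\sum_kr_k\mu_k(\mu_k-1)\leq r+(r-\rho+1)^2.$$
So $p_2\leq b^2$ for $b=r-\rho+1+\sqrt r$. As $\rho\geq c/2$, for large $n$
$$b\leq\frac{n-c}2-\eps n+2+\sqrt n\leq\frac{n-c}2-\frac\eps2\,n.$$

\smallskip
{\it The equations.} Apply Theorem \ref{num} with $A=8$ and with $\eps/2$ in
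place of $\eps$. Since $2^{c+r}d\leq8^n$, the assumptions of
\S\ref{contactsect} hold. By Lemma \ref{rr} all $d_i\geq2$, so $c\leq r$.
For each $j<c$, the left side of \eqref{room} is at most
$r+c\leq2r\leq n$. Proposition \ref{contact}, applied $c$ times, produces
$c$ transverse equations. They generate $I(X)$ by Lemma \ref{prime}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ircor}]
Part (1) follows from the case $\eps=\frac16$. For (2), let $a=\dim\cC$.
We use results of Beltrametti--Sommese--Wi\'sniewski, Wi\'sniewski and
Hwang, collected in \cite[Theorem 2.2]{IR}. Since $a\geq(n-1)/2$, the
corresponding family of lines can be contracted. The fiber $F$ through $x$
is Fano of index $a+2$, and $\cC$ is its variety of lines through $x$ and
spans $\PP T_xF$. Let $f=\dim F>n/2$. The hypothesis $a>2(f-1-a)$ means that
$a+2\geq(2f+5)/3$. By (1), $F$ is a complete intersection, say of degrees
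$d_i$. Expanding its equations at $x$ shows that $\cC$ is cut out in
$\PP T_xF$ by $\sum(d_i-1)=f-1-a$ forms.
\end{proof}

\section{Manifolds cut out by equations of bounded degree}

\begin{proof}[Proof of Theorem \ref{cubic}]
We may assume that $X$ is nondegenerate and $c\geq1$. As $c\leq n/2$, we
have $\Pic X=\ZZ h$ by Barth--Larsen. The bundle $\cN^*(D)=E^*(D-1)$ is
generated by the differentials of the equations of degree $D$. Hence the
slopes of $E$ lie in $[0,D-1]$. This gives $r\leq(D-1)c\leq n$, and
$p_2\leq(D-1)r\leq Dn$ by \eqref{bog}. B\'ezout's theorem gives
$d\leq D^c$.

So Theorem \ref{num} applies with $A=4D$, $\eps=\frac15$ and $b=\sqrt{Dn}$,
and the assumptions of \S\ref{contactsect} hold. The polynomial
$\prod(1+(D-d_i)z)$ records the Chern numbers of $\cN^*(D)$, so its
coefficients are nonnegative. Hence all $d_i\leq D$.

Let $j$ be the number of $d_i$ smaller than $D$. At each of the first $j$
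steps, the left side of \eqref{room} is at most $(D-1)c\leq n$. So
Proposition \ref{contact} gives transverse forms $P_1,\dots,P_j$ of degrees
$d_1,\dots,d_j$. Let $\cN'\subset\cN$ be the kernel of their differentials.
The bundle $\cN'^*(D)$ has trivial determinant and is generated by the
differentials of equations of degree $D$. Choose $c-j$ of these that form a
basis at one point. Their determinant is a nonzero constant, so they form
a basis everywhere. We now have $c$ transverse equations, and Lemma
\ref{prime} completes the proof.
\end{proof}

\end{document}
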